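# Finite generation over strongly F-regular rings, and the equivalence of F-regularity and strong F-regularity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the symbolic Rees algebra of every divisorial ideal in an excellent strongly F-regular ring is finitely generated, in every dimension and every prime characteristic. It follows that excellent F-regular rings are strongly F-regular, and that Q-factorial globally F-regular projective varieties are Mori dream spaces. We also deduce that the F-signature of a strongly F-regular ring is a difference of two Hilbert–Kunz multiplicities. In the opposite direction, we construct a three-dimensional splinter that is not weakly F-regular.

## 1. Introduction

All rings have prime characteristic $p$, and $q$ denotes a power of $p$. A Noetherian ring is *weakly F-regular* if all its ideals are tightly closed, and *F-regular* if all its localizations are weakly F-regular. It is a *splinter* if it is a direct summand of every module-finite extension. One has

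$$\text{strongly F-regular}\Rightarrow\text{F-regular}\Rightarrow\text{weakly F-regular}\Rightarrow\text{splinter}.$$

Whether these implications can be reversed is a basic problem going back to Hochster and Huneke.

Aberbach and Enescu [AE] tied this problem to the F-signature $s(R)$. Let $(R,\mathfrak m)$ be reduced, local and F-finite. Let $I_t$ be a decreasing sequence of irreducible $\mathfrak m$-primary ideals cofinal with the powers of $\mathfrak m$, with socle representatives $u_t$. Their **Condition (A)** asks for $t_0$ such that

$$(I_t^{[q]}:u_t^q)=(I_{t_0}^{[q]}:u_{t_0}^q)\qquad\text{for all }t\ge t_0\text{ and all }q.$$

They proved it for $\mathbb N$-graded rings, and for strongly F-regular rings that are Q-Gorenstein on the punctured spectrum.

### Previous results

Tucker [Tu] proved that $s(R)$ always exists. Polstra and Tucker [PT] proved that it is the infimum of the differences $e_{HK}(I)-e_{HK}(J)$ over ideals $I\subsetneq J$ of finite colength. Watanabe and Yoshida [WY] expected the infimum to be attained. Aberbach and Polstra [AP] proved this for F-regular rings in which a symbolic power of the anticanonical ideal has analytic spread at most two on the punctured spectrum.

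Weak and strong F-regularity agree in dimension at most three [Wi], for rings that are Q-Gorenstein on the punctured spectrum [Mac], and for $\mathbb N$-graded rings over a field [LS]. Without such hypotheses, F-regular rings were known to be strongly F-regular only in dimension at most four [AP, B+].

Aberbach, Huneke and Polstra [AHP] reduced the last statement, in all dimensions, to a conjecture: divisorial symbolic Rees algebras over excellent strongly F-regular rings are Noetherian. This conjecture was known in dimension at most three, through the minimal model program; see the account in [AHP]. Datta, Schwede and Tucker [DST] proved an analogue for monoid algebras.

Splinters are known to be F-regular when they are Q-Gorenstein [Si], and more generally when the anticanonical algebra is finitely generated (Singh; see [CEMS]). Projective splinters are studied in [B+, KV].

### New results

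For a Weil divisor $D$ on a normal domain $R$ with fraction field $K$, put

$$R(D)=\{x\in K^\times:\operatorname{div}x+D\ge0\}\cup\{0\},\qquad T(R,D)=\bigoplus_{n\ge0}R(nD)t^n .$$

**Theorem A.** *Let $R$ be an excellent strongly F-regular domain and $D$ a Weil divisor. Then $T(R,D)$ is a finitely generated $R$-algebra. If $R$ is local and F-finite, then $T(R,D)$ is a finite module over the subalgebra generated in degrees at most $1/s(R)$.*

**Theorem B.**

1. *Every excellent F-regular ring is strongly F-regular.*
2. *For algebras of finite type over a field of infinite transcendence degree over $\mathbb F_p$, such as any uncountable field, weak and strong F-regularity are equivalent.*

**Theorem C.** *Let $(R,\mathfrak m)$ be an F-finite normal Cohen–Macaulay local domain that is strongly F-regular on the punctured spectrum. Then $R$ satisfies Condition (A). Hence there is an irreducible $\mathfrak m$-primary ideal $I$, with socle representative $u$, such that*

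$$s(R)=e_{HK}(I)-e_{HK}(I+uR).$$

*In particular, this holds for every F-finite strongly F-regular local ring.*

**Theorem D.** *For every prime $p$ there is a complete F-finite local splinter of characteristic $p$ and dimension three that is not weakly F-regular.*

Thus the first implication above is an equivalence and the third is strict. We do not settle the middle one for arbitrary excellent rings. By Theorem B, the full "weak implies strong" conjecture is now equivalent to the assertion that weak F-regularity localizes.

The main new idea is in Section 3. If $x\in R(qD)$, then maps $R^{1/q}\to R$ send $x^{m/q}R^{1/q}$ into $R(mD)$. Positivity of $s(R)$ and a length count force some of these images, with $1\le m\le 1/s(R)$, to have asymptotically minimal value along any given valuation. No resolution of singularities or minimal model theory is used. The degree bound extends the bound $1/s(R)$ for the order of a torsion divisor class, due to Carvajal-Rojas [CR].

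## 2. Conventions and quoted results

A local domain $R$ is *strongly F-regular* if for every $c\neq0$ there is $q$ such that $R\to R^{1/q}$, $1\mapsto c^{1/q}$, is pure. A Noetherian ring is strongly F-regular if all its local rings are. For F-finite rings this is the usual notion. Excellent weakly F-regular rings are normal and Cohen–Macaulay. F-finite rings are excellent and have dualizing complexes.

Besides standard commutative algebra and algebraic geometry, we use the following.

**(F1)** [Tu, AL] Let $R$ be an F-finite local domain. Let $a_q$ be the largest rank of a free summand of $R^{1/q}$, and put $r_q=[K^{1/q}:K]$. Then $s(R)=\lim a_q/r_q$ exists. It is positive if and only if $R$ is strongly F-regular.

**(F2)** [HH1, Theorem 3.3] Let $R$ be an F-finite domain and $c\ne0$ an element with $R_c$ regular. If some $R$-linear map $R^{1/q}\to R$ with $q>1$ sends $c^{1/q}$ to $1$, then $R$ is strongly F-regular.

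**(F3)** [Ha, §3] An excellent strongly F-regular local ring has a faithfully flat local extension that is F-finite and strongly F-regular. One completes and applies the $\Gamma$-construction.

**(F4)** [AHP, second main theorem] An excellent weakly F-regular local ring is strongly F-regular if its anticanonical algebra is Noetherian at every non-maximal prime.

**(F5)** (Murthy; Hochster–Huneke [HH3, Theorem 8.1]) A weakly F-regular algebra of finite type over a field of infinite transcendence degree over $\mathbb F_p$ is F-regular.

**(F6)** [HH2] If $(R,\mathfrak m)$ is an excellent local domain with absolute integral closure $R^+$, then $H^i_{\mathfrak m}(R^+)=0$ for $i<\dim R$.

For F-finite rings, (F3) and (F4) are not needed; see Remark 5.3.

## 3. Finite generation

**Lemma 3.1.** *Let $O$ be a discrete valuation ring with valuation $v$. Let $\Lambda$ be a free $O$-module of rank $n$ with an injective endomorphism $\theta$. Let $\iota:O^a\to\Lambda$ and $\Phi:\Lambda\to O^a$ satisfy $\Phi\iota=\mathrm{id}$. Suppose that $0\ne b\in O$ and*

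$$\Phi\theta^m\iota\equiv0\pmod b\qquad(1\le m\le M).$$

*Then*

$$\big((M+1)a-n\big)\,v(b)\le M\,v(\det\theta).$$

*Proof.* Rescale $v$ so that the length $\ell(O/x)$ equals $v(x)$. Put $\bar\Lambda=\Lambda/b\Lambda$. Let $U_0\subseteq\bar\Lambda$ be the image of $\iota$, and put

$$U_j=U_0+\theta U_0+\dots+\theta^jU_0 .$$

Modulo $b$, the map $\Phi$ sends $U_0$ isomorphically onto $(O/b)^a$, and it kills $\theta U_j$ for $j<M$. Hence

$$U_{j+1}=U_0\oplus\theta U_j\qquad(0\le j<M).$$

The kernel of $\theta$ on $\bar\Lambda$ has the same length as its cokernel. That length is at most $\ell(\Lambda/\theta\Lambda)=v(\det\theta)$. Therefore

$$\ell(U_{j+1})\ge a\,v(b)+\ell(U_j)-v(\det\theta).$$

Summing gives $n\,v(b)\ge\ell(U_M)\ge(M+1)a\,v(b)-M\,v(\det\theta)$. ∎

Changing $D$ by a principal divisor does not change $T(R,D)$ up to graded isomorphism. So we may assume $D\le0$, and then each $R(nD)$ with $n\geq 0$ is an ideal.

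Every $R$-linear map $\phi:R^{1/q}\to R$ extends to a $K$-linear map $K^{1/q}\to K$. For every Weil divisor $G$,

$$\phi\big(R(qG)^{1/q}\big)\subseteq R(G).\tag{3.1}$$

Indeed, at a height one prime $Q$ write $R(G)_Q=yR_Q$. Then $R(qG)_Q^{1/q}=yR_Q^{1/q}$, which $\phi$ maps into $yR_Q$.

**Proposition 3.2.** *Let $R$ be an F-finite strongly F-regular local ring, let $D\le0$, and put $M=\lfloor1/s(R)\rfloor$. Let $v$ be a $\mathbb Z$-valued valuation of $K$ that is nonnegative on $R$, and let $v_n$ be the least value of $v$ on $R(nD)$. Then*

$$\inf_{n\ge1}\frac{v_n}{n}=\min_{1\le m\le M}\frac{v_m}{m}.$$

*Proof.* Call the infimum $\lambda$. The sequence $v_n$ is subadditive, so $\lambda=\lim v_n/n$. Suppose the assertion fails. Then

$$\beta:=\min_{1\le m\le M}(v_m-m\lambda)>0 .$$

Fix $\varepsilon>0$ and a rational number $\mu$ with $\lambda-\varepsilon<\mu\le\lambda$. Extend $v$ to $K(t)$ by

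$$v\Big(\sum x_it^i\Big)=\min_i\big(v(x_i)-i\mu\big).$$

This valuation is discrete because $\mu$ is rational. Let $O$ be its valuation ring. Then $R(mD)t^m\subseteq O$ for all $m\ge0$. Let $b$ be an element of least value in $\bigcup_{1\le m\le M}R(mD)t^m$. We have $v(b)\ge\beta$.

Since $(M+1)s(R)>1$, every sufficiently large $q$ satisfies $(M+1)a_q>r_q$ and $v_q<q(\lambda+\varepsilon)$. For such a $q$, put $a=a_q$ and choose:

* $x\in R(qD)$ with $v(x)=v_q$;
* $c_1,\dots,c_a\in R^{1/q}$ and an $R$-linear map $\Phi:R^{1/q}\to R^a$ sending them to the standard basis.

Extend $\Phi$ to a $K(t)$-linear map $L\to K(t)^a$, where $L=K^{1/q}(t)$ has degree $r_q$ over $K(t)$. Set

$$\theta=x^{1/q}t\in L,\qquad \Lambda=\sum_{j=1}^a\ \sum_{m=0}^{q-1}O\,\theta^mc_j\subseteq L .$$

The $O$-module $\Lambda$ is finitely generated and torsion-free, so it is free of some rank $n\le r_q$. It is stable under multiplication by $\theta$, because $\theta^q=xt^q\in O$. On $\Lambda$ we have $(\det\theta)^q=(xt^q)^n$. Thus

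$$v(\det\theta)=n\Big(\frac{v_q}{q}-\mu\Big)\le2\varepsilon r_q .$$

For all $m\ge0$ we have $x^mc_j^q\in R(qmD)$. By (3.1), every coordinate of $\Phi(\theta^mc_j)$ lies in $R(mD)t^m$. Hence $\Phi(\Lambda)\subseteq O^a$, and $\Phi(\theta^mc_j)\in bO^a$ for $1\le m\le M$.

Apply Lemma 3.1, with $\iota$ sending the standard basis to the $c_j$. It gives

$$\big((M+1)a_q-r_q\big)\beta\le2M\varepsilon r_q .$$

Divide by $r_q$ and let $q\to\infty$:

$$\big((M+1)s(R)-1\big)\beta\le2M\varepsilon .$$

The left side is positive and independent of $\varepsilon$. This is a contradiction for small $\varepsilon$. ∎

**Proof of Theorem A.** Write $T=T(R,D)$, with $D\le0$.

*The F-finite local case.* Let $T'\subseteq T$ be the subalgebra generated in degrees at most $M=\lfloor1/s(R)\rfloor$. Put

$$h=M!,\qquad I=\sum_{m=1}^MR(mD)^{h/m},$$

so that $It^h\subseteq T'$. Let $x\in R(nD)$ with $n\geq1$. For every discrete valuation $v$ of $K$ that is nonnegative on $R$, Proposition 3.2 gives

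$$v(x^h)\ge hv_n\ge nh\min_{1\le m\le M}\frac{v_m}{m}=v(I^n).$$

By the valuative criterion, $x^h$ lies in the integral closure of $I^n$. So $(xt^n)^h$ is integral over $R[It^h]$, and $T$ is integral over $T'$. Both rings have fraction field $K(t)$. The excellent domain $T'$ has finite normalization, so $T$ is a finite $T'$-module.

*The excellent local case.* Take $R\to R'$ as in (F3). Reflexive hulls commute with flat base change, so $T\otimes_RR'=T(R',D')$, where $R'(D')=R(D)R'$. This algebra is generated in bounded degrees. By faithful flatness, so is $T$.

*The general case.* We spread out as in [AHP]. Fix a prime $P$. Since $T_P$ is finitely generated, there is $h$ such that $I=R(hD)$ satisfies $I^n_P=R(nhD)_P$ for all $n$.

The set $\bigcup_n\operatorname{Ass}(R/I^n)$ is finite [Br], and none of its members of height at least two is contained in $P$. Choose $f\notin P$ lying in all those members. Then $I^n_f=R(nhD)_f$ for all $n$, since both ideals are unmixed and they agree in codimension one.

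Cover $\operatorname{Spec}R$ by finitely many such open sets and take a common multiple of the integers $h$. We obtain $h$ with $R(nhD)=R(hD)^n$ for all $n$. Then $T$ is integral over the excellent domain $R[R(hD)t^h]$, and the extension of fraction fields is finite. So $T$ is finite over that ring. ∎

The degree bound is sharp. Let $R$ be the $n$th Veronese subring of $k[x,y]$, localized at the origin, so that $s(R)=1/n$. For a suitable $D$, the algebra $T$ is spanned over $R$ by the monomials $x^iy^jt^m$ with $i+j\equiv m\pmod n$. The element $t^n$ is not integral over the subalgebra generated in $t$-degrees less than $n$.

## 4. Consequences

**Proof of Theorem B.** For (1), we may assume that $R$ is local and induct on its dimension. At every non-maximal prime $P$, the ring $R_P$ is strongly F-regular by induction. Its anticanonical algebra is Noetherian by Theorem A. So $R$ is strongly F-regular by (F4). Part (2) follows from (1) and (F5). ∎

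The next lemma is well known when finite generation is assumed (Watanabe; see [CEMS]).

**Lemma 4.1.** *If $R$ is an F-finite strongly F-regular domain, then so is $T=T(R,D)$. In particular, $T$ is Cohen–Macaulay.*

*Proof.* By Theorem A, $T$ is Noetherian and F-finite. Choose $0\neq c\in R$ such that $R_c$ is regular and $D$ is principal on $R_c$. Then $T_c$ is regular. Choose $q>1$ and $\phi:R^{1/q}\to R$ with $\phi(c^{1/q})=1$. Send $(zt^n)^{1/q}$ to $\phi(z^{1/q})t^{n/q}$ if $q\mid n$, and to $0$ otherwise. By (3.1), this defines a $T$-linear map $T^{1/q}\to T$ taking $c^{1/q}$ to $1$. Apply (F2). ∎

**Corollary 4.2.**

1. *If $R$ is an F-finite strongly F-regular domain and $D_1,\dots,D_r$ are Weil divisors, then $\bigoplus_{\mathbf n\in\mathbb N^r}R(\sum n_iD_i)$ is a finitely generated $R$-algebra.*
2. *If $X$ is a globally F-regular projective variety over an algebraically closed field and $D_1,\dots,D_r$ are Weil divisors, then $\bigoplus_{\mathbf n\in\mathbb Z^r}H^0(X,\sum n_iD_i)$ is finitely generated. If $X$ is also Q-factorial, it is a Mori dream space.*

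*Proof.* (1) Put $T=T(R,D_1)$. Let $W\subseteq\operatorname{Spec}T$ be the preimage of the regular locus of $R$. It is the total space of a line bundle over that locus. At a singular prime of $R$ there is a regular sequence of length two. It is regular on every reflexive module, hence on $T$. So the complement of $W$ has codimension at least two.

For a divisor $G$ on $R$, let $G_T$ be the closure of its pullback to $W$. Taking sections over $W$ gives

$$T(G_T)=\bigoplus_{n\ge0}R(nD_1+G)t^n .$$

Now induct on $r$, using Lemma 4.1.

(2) We may assume $\dim X>0$. For $H$ ample, the ring $R=\bigoplus_nH^0(X,nH)$ is strongly F-regular. The divisorial module of the cone over a divisor $G$ is $\bigoplus_{n\in\mathbb Z}H^0(X,G+nH)$. Apply (1) to the cones over $\pm D_1,\dots,\pm D_r$. The part of degree zero in $H$ is again finitely generated, and it surjects onto the algebra in question. Finally, $H^1(X,\mathcal O_X)=0$, so $\operatorname{Pic}X$ is finitely generated. This gives the last assertion. ∎

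## 5. Condition (A)

Let $R$ be as in Theorem C, of dimension $d$, with canonical module $\omega=R(K_R)$. Let $E=H^d_{\mathfrak m}(\omega)$ be the injective hull of the residue field. Condition (A) is clear for regular rings, by flatness of Frobenius, so assume $d\ge2$.

The strategy of using annihilators that grow linearly comes from [AP, AHP]. We need a form that applies to every multiple of a divisor.

**Proposition 5.1.** *Let $D$ be a Weil divisor, let $1\le i\le d-2$, and let $P$ be a prime of height $i+1$. There is $f\notin P$ such that*

$$f^n\operatorname{Ext}^i_R(R(nD),\omega)=0\qquad\text{for all }n\ge1 .$$

*Proof.* Assume $D\le0$, put $T=T(R,D)$, and choose $g\in\mathfrak m\setminus P$. The ring $R_g$ is strongly F-regular. By Theorem A and Lemma 4.1, $T_g$ is finitely generated over $R_g$ and Cohen–Macaulay.

*Step 1: a Noetherian approximation to $T$.* The graded ring $T_P$ has dimension $i+2$ at its homogeneous maximal ideal. The ideal $PR_P$ contains a $T_P$-regular sequence of length two. Hence $\dim T_P/PT_P\le i$.

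Choose homogeneous $z_1,\dots,z_i\in T$ of positive degree such that $T_P/(P,z_1,\dots,z_i)T_P$ has finite length. Map the graded polynomial ring $S=R[X_1,\dots,X_i]$ to $T$ by $X_j\mapsto z_j$. By Nakayama's lemma, $T_P$ is finite over $S_P$. After replacing $g$ by a multiple outside $P$, we may assume that $T_g$ is finite over $S_g$.

Let $N$ be the integral closure of $R[z_1,\dots,z_i]$ in $K(t)$. It is a graded normal domain, finite over $S$ by excellence. The ring $T$ is integrally closed, being the intersection of the polynomial rings $T_Q$ over the height one primes $Q$ of $R$. Hence $N\subseteq T$ and $N_g=T_g$.

Choose $0\neq b\in R$ with $bt\in N$. Since $T_n\subseteq Rt^n$, we have $b^nT_n\subseteq N$. Let $\kappa$ bound the orders of $b$ at the finitely many height one primes of $N$ containing $g$. Elements of $g^{\kappa n}T_n$ have nonnegative order at those primes. They also have nonnegative order at the other height one primes, because $T\subseteq N_g$. Thus

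$$g^{\kappa n}T_n\subseteq N_n\subseteq T_n.\tag{5.1}$$

*Step 2: a uniform annihilator for $N$.* Let $F_\bullet$ be a resolution of $N$ by finitely generated graded free $S$-modules. Its degree $n$ part is an $R$-free resolution of $N_n$. Put $\omega_S=\omega\otimes_RS$ and $\mathfrak x=(X_1,\dots,X_i)$. The only nonzero local cohomology module of $\omega_S$ with support in $\mathfrak x$ is

$$H^i_{\mathfrak x}(\omega_S)\cong\bigoplus_n\operatorname{Hom}_R(S_n,\omega).$$

Tensoring $\operatorname{Hom}_S(F_\bullet,\omega_S)$ with the Čech complex on the $X_j$ therefore gives a spectral sequence

$$H^a_{\mathfrak x}\big(\operatorname{Ext}^j_S(N,\omega_S)\big)\ \Longrightarrow\ \bigoplus_n\operatorname{Ext}_R^{a+j-i}(N_n,\omega).$$

Only the indices $i\le j\le2i$ contribute to $\operatorname{Ext}^i_R$.

At the homogeneous maximal ideal, $S_P$ has dimension $2i+1$, and $N_P=T_P$ is Cohen–Macaulay of dimension $i+2$. So $\operatorname{Ext}^j_S(N,\omega_S)_P=0$ unless $j=i-1$. These Ext modules are finitely generated over $S$, so one element of $R\setminus P$ kills those with $i\le j\le 2i$. A power $g'$ of that element kills $\operatorname{Ext}^i_R(N_n,\omega)$ for all $n$.

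By (5.1), multiplication by $g^{\kappa n}$ on $T_n$ factors through $N_n$. Hence $f=g^\kappa g'$ works. ∎

We turn this into a statement about products, in the spirit of the Raynaud–Gruson criterion for Mittag-Leffler modules.

**Proposition 5.2.** *For any sequence $B_j=R^{1/q_j}$, the natural map*

$$E\otimes_R\prod_jB_j\longrightarrow\prod_j(E\otimes_RB_j)$$

*is injective.*

*Proof.* Put $B_j^*=\operatorname{Hom}_R(B_j,R)$. Let $\mathcal I^\bullet$ be a finite injective resolution of $\omega$, and put $M_j=\operatorname{Hom}_R(B_j^*,\mathcal I^\bullet)$. Evaluation gives maps

$$\omega\otimes B_j\xrightarrow{\ \eta_j\ }\operatorname{Hom}_R(B_j^*,\omega)\longrightarrow M_j,$$

and hence a commutative square

$$\begin{array}{ccc}
H^d_{\mathfrak m}\big(\prod_j(\omega\otimes B_j)\big)&\longrightarrow&H^d_{\mathfrak m}\big(\prod_jM_j\big)\\
\downarrow&&\downarrow\\
\prod_jH^d_{\mathfrak m}(\omega\otimes B_j)&\longrightarrow&\prod_jH^d_{\mathfrak m}(M_j).
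\end{array}$$

The left map is the one in the statement. Indeed, $\omega$ is finitely presented, and $H^d_{\mathfrak m}(\omega\otimes B)=E\otimes B$ for every module $B$. It suffices to prove that the right and top maps are injective.

*The right map.* Since $R\operatorname{Hom}(R/\mathfrak m^n,\omega)\cong(0:_E\mathfrak m^n)[-d]$, we have

$$\operatorname{Ext}^d_R(R/\mathfrak m^n,M_j)=\operatorname{Hom}_R\big(B_j^*,(0:_E\mathfrak m^n)\big).$$

Ext commutes with products in its second variable. So the right map is

$$\varinjlim_n\prod_j\operatorname{Hom}_R\big(B_j^*,(0:_E\mathfrak m^n)\big)\longrightarrow\prod_j\operatorname{Hom}_R(B_j^*,E),$$

which is injective.

*The top map.* Let $\mathcal C$ be the cone of $\prod_j(\omega\otimes B_j)\to\prod_jM_j$. Its cohomology is

$$H^{-1}=\prod_j\ker\eta_j,\qquad H^0=\prod_j\operatorname{coker}\eta_j,\qquad H^i=\prod_j\operatorname{Ext}^i_R(B_j^*,\omega)\quad(i\ge1).$$

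We claim that each $H^i$ is killed by an ideal of height at least $i+2$, with the unit ideal allowed.

Consider the elements $f$ such that $f\cdot\mathrm{id}_\omega$ factors through a finite free module. They form an ideal defining the non-free locus of $\omega$, so of height at least two. The map $\eta_j$ is natural in $\omega$. It is an isomorphism when $\omega$ is replaced by a finite free module, because $B_j$ is reflexive. So this ideal kills $\ker\eta_j$ and $\operatorname{coker}\eta_j$. This proves the claim for $i\le0$.

For $i\ge d-1$ we have $H^i=0$, because $B_j^*$ has depth at least two.

For $1\le i\le d-2$, write $q_j=p^e$. Duality for Frobenius gives $B_j^*\cong F^e_*R((1-q_j)K_R)$ and

$$\operatorname{Ext}^i_R(B_j^*,\omega)\cong F^e_*\operatorname{Ext}^i_R\big(R((1-q_j)K_R),\omega\big).$$

An element $f$ acts on the right side through $f^{q_j}$. By Proposition 5.1 with $D=-K_R$, the annihilator of $H^i$ lies in no prime of height $i+1$. This proves the claim.

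Grothendieck vanishing now gives $H_{\mathfrak m}^{d-1-i}(H^i)=0$ for all $i$. Hence $H^{d-1}_{\mathfrak m}(\mathcal C)=0$, and the top map is injective. ∎

**Proof of Theorem C.** Write $E=\varinjlim E_t$, where $E_t=R/I_t$, with common socle generator $u$. An element $c$ lies in $(I_t^{[q]}:u_t^q)$ exactly when $u\otimes c^{1/q}=0$ in $E_t\otimes R^{1/q}$.

Suppose Condition (A) fails. Then for each $j$ there are $q_j$ and $b_j\in B_j=R^{1/q_j}$ such that $u\otimes b_j$ is nonzero in $E_j\otimes B_j$ but zero in $E\otimes B_j$.

By Proposition 5.2, $u\otimes(b_j)_j=0$ in $E\otimes\prod B_j$. It is therefore zero in $E_t\otimes\prod B_j$ for some $t$. Projecting to the factor $B_t$ contradicts the choice of $b_t$.

So Condition (A) holds. The formula for $s(R)$, with $I=I_{t_0}$, is derived from Condition (A) in [AE, §1]. ∎

**Remark 5.3.** This gives a proof of Theorem B for F-finite rings that avoids (F4). Let $R$ be local and F-regular. By induction on dimension, Theorem C applies. Let $c\ne0$. Since $I_{t_0}$ is tightly closed, $cu_{t_0}^q\notin I_{t_0}^{[q]}$ for some $q$. By Condition (A), $u\otimes c^{1/q}\ne0$ in $E\otimes R^{1/q}$. So $1\mapsto c^{1/q}$ is pure.

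## 6. A splinter that is not weakly F-regular

### The ring

Let $k$ be an uncountable algebraically closed field of characteristic $p$. Let $C\subset\mathbb P^2_k$ be a smooth ordinary cubic. Choose nine points of $C$ whose classes, together with $\mathcal O_C(1)$, are $\mathbb Z$-linearly independent in $\operatorname{Pic}C$. Let $X$ be the blowup of these points, and identify $C$ with its strict transform. Then

$$C\sim-K_X,\qquad C^2=0,\qquad\operatorname{Pic}X\to\operatorname{Pic}C\ \text{ is injective}.$$

In particular, $C$ is nef, every curve on $X$ meets $C$, and $\mathcal O_C(C)$ is not torsion.

Choose $H$ sufficiently ample that its section ring is generated in degree one and $H^1(X,nH)=0$ for all $n\in\mathbb Z$. By Serre duality, $H^1(X,nH-C)=0$ for all $n$ as well. Let $(R,\mathfrak m)$ be the completion of $\bigoplus_nH^0(X,nH)$ at the vertex. It is an F-finite normal Cohen–Macaulay domain of dimension three, and its punctured spectrum $U$ is regular. The ideal $J$ of the cone over $C$ is isomorphic to $\omega_R$, and $R/J$ is the completed section ring of $(C,H|_C)$.

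The socle generator $u$ of $E=\bigoplus_nH^2(X,K_X+nH)$ has degree zero. If $c\ne0$ has degree one, then $u\otimes c^{1/q}\in E\otimes R^{1/q}$ corresponds to

$$cu^q\in H^2(X,qK_X+H)=H^0(X,(q-1)C-H)^*.$$

This space is zero, because $((q-1)C-H)\cdot C<0$. So $R$ is not strongly F-regular. By [Wi], or by (F4), it is not weakly F-regular.

To show that $R$ is a splinter, we relate $u$ to an étale cover of $C$ and show that no finite extension trivializes that cover.

Two standard remarks will be used. First, purely inseparable covers do not affect connectedness or étale covers, so in such questions we may pass to normal covers that are generically Galois. Second, such a cover is étale over every point where the Galois group acts freely on the geometric fibre.

### Connectedness

**Lemma 6.1.** *If $\pi:Y\to X$ is finite and surjective and $Y$ is integral, then $\pi^{-1}(C)$ is connected.*

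*Proof.* We may assume that $Y$ is normal and generically Galois with group $G$. Write $\pi^*C=Z_1+\dots+Z_r$, where the supports of the $Z_j$ are the connected components. The group $G$ permutes them transitively.

Suppose $r=2$. The quotient of $Y$ by the stabilizer of $Z_1$ is a double cover of $X$, étale over $C$. Every curve meets $C$, so the cover is étale everywhere by purity of the branch locus. This is impossible, because $X$ is simply connected.

Suppose $r\ge3$. We use a familiar Albanese argument; compare [To]. Replace $Y$ by a resolution and the $Z_j$ by their pullbacks. All products $Z_i\cdot Z_j$ vanish, and the numbers $Z_j\cdot\pi^*H$ are equal. By the Hodge index theorem, the $Z_j$ are numerically equivalent.

Restrict $\operatorname{Pic}^0(Y)_{\rm red}$ to the Jacobians of the normalized components of $Z_3$. Let $B$ be the reduced identity component of the kernel. Since $Z_1-Z_2$ is numerically trivial and disjoint from $Z_3$, a positive multiple of it lies in $B$.

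The Poincaré bundle defines a morphism $\alpha:Y\to B^\vee$. It contracts a curve exactly when $B$ maps to zero in the Jacobian of the normalization of that curve. So $\alpha$ contracts every component of $Z_3$. Intersecting with the pullback of an ample divisor shows that $\alpha$ also contracts every component of $Z_1$.

Let $\Gamma$ be the normalization of a component of $Z_1$ that dominates $C$. It follows that $\mathcal O(Z_1-Z_2)|_\Gamma$ is torsion. But this bundle is the pullback of the non-torsion bundle $\mathcal O_C(C)$, a contradiction. ∎

Let $V\to\operatorname{Spec}R$ be the blowup of $\mathfrak m$. The scheme $V$ is regular, its exceptional divisor is $X$ with normal bundle $\mathcal O_X(-H)$, and $U=V\setminus X$. Let $\Delta\subset V$ be the strict transform of $\operatorname{Spec}R/J$. It meets $X$ transversally along $C$. Put $\Delta^\circ=\Delta\cap U$.

For a module-finite extension domain $S$ of $R$, let $Z_S\subset\operatorname{Spec}S$ be the scheme-theoretic preimage of $\Delta^\circ$. Note that $S$ is local, because $R$ is complete.

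**Lemma 6.2.** *The scheme $Z_S$ is connected.*

*Proof.* We may assume that $S$ is normal. Let $\pi:W\to V$ be the normalization of $V$ in the fraction field of $S$.

*Step 1: $\pi^{-1}(\Delta)$ is connected.* The Cartier divisor $\pi^{-1}(X)$ is the closed fibre of $W\to\operatorname{Spec}S$. It is connected by Zariski's connectedness theorem.

The completed local rings of $W$ at closed points are domains of dimension three. By Grothendieck's connectedness theorem, a hypersurface in such a ring has connected punctured spectrum. So any two irreducible components of $\pi^{-1}(X)$ are joined by a chain of components in which consecutive members share a curve.

Each such curve meets $\pi^{-1}(C)$, since its image in $X$ meets $C$. Each component meets $\pi^{-1}(C)$ in a connected set, by Lemma 6.1. Hence $\pi^{-1}(C)$ is connected. By properness, every nonempty closed subset of $\pi^{-1}(\Delta)$ meets $\pi^{-1}(C)$. So $\pi^{-1}(\Delta)$ is connected.

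*Step 2: formal functions extend.* For every $n\ge1$,

$$H^0(n\Delta,\mathcal O)=H^0(n\Delta\cap U,\mathcal O).\tag{6.1}$$

Indeed, each sheaf $\mathcal O_{n\Delta}(lX)/\mathcal O_{n\Delta}$ has a filtration with quotients $\mathcal O_C(-aH-bC)$, where $1\le a\le l$ and $0\le b<n$. These have negative degree, hence no nonzero sections.

*Step 3: idempotents extend.* An idempotent on $Z_S$ lifts uniquely to an idempotent $e$ on the formal completion of $\pi^{-1}(U)$ along $Z_S$. Choose $R$-linear maps $\psi:S\to R^N$ and $\psi':R^N\to S$ such that $\psi'\psi$ is multiplication by a nonzero $f\in R$. By (6.1), the coordinates of $\psi(e)$ extend to formal functions along $\Delta$.

Take an affine open subset of $V$ on which $X$ and $\Delta$ have equations $t$ and $\delta$. Let $\operatorname{Spec}A$ be its preimage in $W$, and let hats denote $\delta$-adic completion. Since $A$ is normal, $t$ is a nonzerodivisor modulo every $\delta^n$. So $\widehat A\subseteq\widehat{A_t}$, and by flatness $f$ is a nonzerodivisor in both rings.

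We have $e\in\widehat{A_t}$ and $fe=\psi'\psi(e)\in\widehat A$. Thus $e$ is an idempotent in the total ring of fractions of $\widehat A$. This ring is normal by excellence, so $e\in\widehat A$.

These local extensions are unique, so they glue. The original idempotent therefore extends to $\pi^{-1}(\Delta)$. By Step 1 it is $0$ or $1$. ∎

### An étale class that survives

Since $C$ is ordinary, there is a class in $H^1_{\text{ét}}(C,\mathbb Z/p)$ whose image spans $H^1(C,\mathcal O_C)$. Let $\xi\in H^1_{\text{ét}}(\Delta^\circ,\mathbb Z/p)$ be its pullback. Its image $\bar\xi$ in

$$H^1(\Delta^\circ,\mathcal O)=H^2_{\mathfrak m}(R/J)=\bigoplus_{n\le0}H^1(C,nH|_C)$$

is nonzero and has degree zero. So $\bar\xi$ is killed by $\mathfrak m$.

**Lemma 6.3.** *For every module-finite extension domain $S$ of $R$, the pullback of $\xi$ to $Z_S$ is nonzero.*

*Proof.* We first show that every prime divisor on $U$ meets $\Delta^\circ$. Suppose one does not, and let $B$ be its closure in $V$. Then $B|_\Delta=nC=nX|_\Delta$ for some $n\ge0$. So $\mathcal O(B)|_C\cong\mathcal O_C(-nH)$. Since $\operatorname{Pic}X$ injects into $\operatorname{Pic}C$, we get $B|_X\sim-nH$. But $B|_X$ is effective and nonzero, a contradiction.

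Also $H^1_{\text{ét}}(U,\mathbb Z/p)=0$ by the Artin–Schreier sequence. Indeed, $H^1(U,\mathcal O)=H^2_{\mathfrak m}(R)=0$, and $x\mapsto x^p-x$ is surjective on the strictly henselian ring $R$.

Now suppose that $\xi$ vanishes on $Z_S$. We may assume that $S$ is normal and generically Galois with group $G$. Let $\Theta\to\Delta^\circ$ be the torsor with class $\xi$. It is connected and regular, hence irreducible. By assumption there is a $\Delta^\circ$-morphism $\sigma:Z_S\to\Theta$. It is finite and dominant, hence surjective.

Since $Z_S$ is connected, there is a homomorphism $\chi:G\to\mathbb Z/p$ such that $\sigma\circ g=\chi(g)\cdot\sigma$. The group $G$ acts transitively on geometric fibres and $\sigma$ is surjective, so $\chi$ is surjective.

The map $\sigma$ is constant on the orbits of $\ker\chi$. So the cyclic degree $p$ cover $\operatorname{Spec}S^{\ker\chi}$ has $p$ points over every geometric point of $\Delta^\circ$, and is therefore étale over $\Delta^\circ$. By purity and the first paragraph, it is étale over $U$. Since it is connected, this contradicts $H^1_{\text{ét}}(U,\mathbb Z/p)=0$. ∎

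**Proof of Theorem D.** Since $H^2_{\mathfrak m}(R)=0$, the connecting map $H^2_{\mathfrak m}(R/J)\to H^3_{\mathfrak m}(J)=E$ is injective. It sends $\bar\xi$ to a socle generator $u$.

Suppose that some module-finite extension $R\subseteq S$ does not split. We may take $S$ to be a domain. Then $u\otimes1=0$ in $E\otimes S$, so $u$ maps to zero in $H^3_{\mathfrak m}(JS)$. Hence the image of $\bar\xi$ in $H^2_{\mathfrak m}(S/JS)$ lifts to $H^2_{\mathfrak m}(S)$. By (F6), the lift dies in a larger finite extension. So we may assume that $S$ is normal and that $\bar\xi$ maps to zero in

$$H^2_{\mathfrak m}(S/JS)=H^1(Z_S,\mathcal O).$$

The scheme $Z_S$ is a Cartier divisor in a normal scheme, so it has no embedded points. The pushforward of its structure sheaf to $\Delta^\circ$ is therefore torsion-free, and embeds in some $\mathcal O_{\Delta^\circ}^N$. Since $H^0(\Delta^\circ,\mathcal O)=R/J$, the ring $H^0(Z_S,\mathcal O)$ is finite over $R$. Thus $x\mapsto x^p-x$ is surjective on it.

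By the Artin–Schreier sequence, $H^1_{\text{ét}}(Z_S,\mathbb Z/p)$ injects into $H^1(Z_S,\mathcal O)$. So $\xi$ vanishes on $Z_S$, contradicting Lemma 6.3. Hence $R$ is a splinter, and we have already seen that it is not weakly F-regular. ∎
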